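\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\eps}{\varepsilon}

\title[Singular foliations and absence of SRB measures]{Singular invariant foliations and absence of SRB measures for $C^1$-generic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
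We prove that the absolute continuity theorems of Anosov and Pesin fail for $C^1$-generic diffeomorphisms. A generic volume preserving diffeomorphism has a set of full volume which is null in every leaf of every foliation tangent to a dominated bundle. This includes the stable and unstable foliations of Anosov diffeomorphisms. A generic diffeomorphism in $\Diff^1(M)$ has a single set, of full measure for all invariant probabilities, which is null in every submanifold whose tangent spaces contain an Oseledets space. Hence a $C^1$-generic diffeomorphism of any closed manifold has no SRB measure and no $u$-Gibbs measure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$, with normalized volume $\Vol$. A continuous $Df$-invariant splitting $TM=E_1\oplus\dots\oplus E_p$ into nonzero bundles is {\bf dominated} if there are $C>0$ and $\kappa<1$ such that
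$$\|Df^nv\|\le C\kappa^n\|Df^nv'\|$$
for all $n\ge0$, all $x$ and $i$, and all unit vectors $v\in E_i(x)$, $v'\in E_{i+1}(x)$. A {\bf dominated bundle} is a sum of some, but not all, of the $E_i$. Examples are the bundles $E^s,E^u$ of an Anosov diffeomorphism and the bundles $E^s,E^c,E^u,E^{cs},E^{cu}$ of a partially hyperbolic one.

The ergodic theory of these maps rests on absolute continuity. If $f$ is $C^{1+\alpha}$, a set of full volume has full leaf volume in almost every stable leaf and almost every unstable leaf. This is due to Anosov \cite{An}, to Brin and Pesin \cite{BP} in the partially hyperbolic case, and to Pesin \cite{Pe} in the nonuniform case. Center foliations behave differently. Shub and Wilkinson \cite{SW} found center foliations for which a set of full volume is null in every leaf, a phenomenon known as Fubini's nightmare; see also \cite{RW,Go,AVW}. Ponce, Tahzibi and Var\~ao \cite{PTV} found derived from Anosov diffeomorphisms of $\mathbb T^3$ for which such a set has one point in each center leaf. In these works the strong foliations are the regular objects with which the center is compared.

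In class $C^1$ the strong foliations can also be pathological. Robinson and Young \cite{RY}, starting from Bowen's horseshoe of positive measure \cite{Bo}, built a $C^1$ Anosov diffeomorphism whose invariant foliations are not absolutely continuous. Fuentes \cite{Fu} showed that pathology is generic in an abstract space of H\"older foliations. These results do not describe a typical diffeomorphism, and there are reasons to expect a typical one to behave well. A $C^1$-generic conservative diffeomorphism satisfies Pesin's entropy formula \cite{Ta,ST}. If it has positive entropy, then it is ergodic and nonuniformly hyperbolic \cite{ACW}, it has stable and unstable manifolds \cite{ABC}, and by recent work it is even stably ergodic \cite{Dich}.

Our first theorem shows that absolute continuity nevertheless fails generically, for all dominated bundles at once. By a \emph{submanifold} we mean an injectively immersed $C^1$ submanifold $D$ of positive dimension, and $\Leb_D$ is its induced volume. We say that $D$ is \emph{tangent to} $E$ if $T_xD=E(x)$ for all $x\in D$. \emph{Generic} means belonging to a residual set in the $C^1$ topology.

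\begin{thmA}
A generic $f\in\Diff^1_{\Vol}(M)$ has a Borel set $Z$ with $\Vol(Z)=1$ such that $\Leb_D(Z\cap D)=0$ for every submanifold $D$ tangent to a dominated bundle of $f$.
\end{thmA}

No integrability is assumed, and there are no exceptional leaves. Thus the stable and unstable foliations of a generic conservative Anosov diffeomorphism both exhibit Fubini's nightmare. As far as we know, this is new even on $\mathbb T^2$. For a generic conservative derived from Anosov diffeomorphism of $\mathbb T^3$, one set of full volume is null in all leaves of $\mathcal F^s$, $\mathcal F^c$, $\mathcal F^u$, $\mathcal F^{cs}$ and $\mathcal F^{cu}$. For a symplectic version, see Remark \ref{r.symp}.

For $C^2$ diffeomorphisms, Ledrappier and Young \cite{LY} proved that the entropy formula forces absolutely continuous conditional measures on unstable manifolds. In class $C^1$ this implication is generically false.

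\begin{corB}
Let $f\in\Diff^1_{\Vol}(M)$ be generic, with positive metric entropy. Then $\Vol$ satisfies Pesin's entropy formula, but its conditional measures on stable manifolds and on unstable manifolds are singular.
\end{corB}

\subsection{Other invariant measures and Lyapunov exponents}

For dissipative maps the role of volume is played by SRB and $u$-Gibbs measures. These are the invariant probabilities with absolutely continuous conditional measures on unstable and on strong unstable manifolds, respectively. Every $C^2$ hyperbolic attractor carries an SRB measure, and every $C^2$ partially hyperbolic attractor carries a $u$-Gibbs measure \cite{PS}.

In class $C^1$, Campbell and Quas \cite{CQ} showed that the physical measure of a generic expanding circle map is singular. Avila and Bochi \cite{AB} proved that a generic map of any closed manifold has no invariant probability absolutely continuous with respect to volume. That theorem does not exclude SRB measures, which are usually singular with respect to volume even for smooth maps.

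We treat all invariant measures and all Oseledets directions together, with no hyperbolicity or domination. Let $x$ be an Oseledets regular point and let $E$ be one of its Oseledets spaces. A subspace $V\subset T_xM$ {\bf covers} $E$ if the projection to $E$ along the other Oseledets spaces maps $V$ onto $E$. This holds, for instance, when $V\supset E$.

\begin{thmC}
A generic $f\in\Diff^1(M)$ has a Borel set $Z$ of Oseledets regular points with the following properties.
\begin{enumerate}
\item $\mu(Z)=1$ for every $f$-invariant probability $\mu$.
\item For every submanifold $D$ and $\Leb_D$-almost every $x\in D\cap Z$, the space $T_xD$ covers no Oseledets space at $x$.
\end{enumerate}
\end{thmC}

The case $D=M$ is the theorem of Avila and Bochi for diffeomorphisms.

\begin{corD}
Let $f\in\Diff^1(M)$ be generic and let $\mu$ be any $f$-invariant probability.
\begin{enumerate}
\item The conditional measures of $\mu$ are singular along every family of submanifolds whose tangent spaces contain an Oseledets space $\mu$-almost everywhere. In particular, $f$ has no SRB measure and no $u$-Gibbs measure.
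\item If $\mu$ has simple Lyapunov spectrum, it is carried by a set which meets every $C^1$ curve in zero length.
\end{enumerate}
\end{corD}

\begin{remark}
Some authors use the name SRB for physical measures. A generic hyperbolic attractor does have a unique physical measure, by Qiu \cite{Qi}. Corollary D says that this measure is singular along the unstable leaves.
\end{remark}

Both proofs use perturbations which are small in $C^1$ and arbitrarily smaller in $C^0$. In Theorem A, the $C^0$ bound controls the \emph{average} Jacobian over every tangent disk, while the perturbation changes the Jacobian by a huge factor at \emph{most} points of $M$. The change comes from the concavity of the logarithm, as in \cite{SW} and in Baraviera--Bonatti \cite{BB}. In Theorem C we compress one coordinate along a tower, an idea of \cite{AB}. The difficulty is that the measure and its Oseledets splitting belong to the perturbed map, so they are unknown when the coordinate is chosen. We choose it from the past and the future of the tower, neither of which is perturbed.

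\section{Preliminaries}

\subsection{Disintegration}

Let $\xi$ be a measurable partition for a probability $\mu$, with conditional measures $\mu_x$. Suppose that each element $\xi(x)$ lies in a submanifold $D(x)$. The conditional measures are \emph{singular} if $\mu_x\perp\Leb_{D(x)}$ for $\mu$-almost every $x$. A set of full $\mu$-measure has full $\mu_x$-measure for almost every $x$. So it suffices to find such a set which is null in each $D(x)$.

\subsection{Dominated splittings and Lyapunov exponents}\label{s.dom}

We use the standard properties of dominated splittings \cite[Appendix B]{BDV}. Such a splitting is determined by the dimensions of its bundles. It has a continuation $E_{1,g}\oplus\dots\oplus E_{p,g}$ for all $g$ that are $C^1$-close to $f$, depending continuously on $g$, with uniform constants. Write $E_{\ge a}=\bigoplus_{i\ge a}E_i$, and define $E_{\le a}$ similarly. If a subspace $V$ is close to $E_{\ge a}$, then $Df^nV$ is $C\kappa^n$-close to $E_{\ge a}$. The same holds for $E_{\le a}$ under $f^{-n}$.

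Let $\sigma_1(A)\le\dots\le\sigma_d(A)$ be the singular values of an invertible linear map $A$, and put
$$R_k(A,v)=\frac{\|Av\|}{\sigma_{k+1}(A)},\qquad 0\le k<d.$$
Take an orthonormal basis of singular vectors, ordered in the same way, and let $S_k(A)$ be the span of the first $k$. If a unit covector $\ell$ vanishes on $S_k(A)$, then
\begin{equation}\label{e.sing}
|\ell(v)|\le R_k(A,v)\quad\text{for all }v.
\end{equation}

Let $\Reg(f)$ be the set of Oseledets regular points. It is Borel and invariant, and it has full measure for all invariant probabilities. For $k+l<d$, let $\Reg_{k,l}$ be the set of regular points with a splitting
$$T_xM=E^-(x)\oplus E^0(x)\oplus E^+(x),\qquad \dim E^-=k,\quad\dim E^+=l,$$
where $E^0$ is one Oseledets space and $E^-$, $E^+$ are the sums of those with smaller and larger exponents. Suppose that $\zeta>0$ is smaller than the distance from the exponent of $E^0(x)$ to the other exponents. Then, for all large $n$ and all unit vectors $v^\pm\in E^\pm(x)$,
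\begin{equation}\label{e.gap}
R_k(D_xf^n,v^-)\le e^{-\zeta n},\qquad R_l(D_xf^{-n},v^+)\le e^{-\zeta n}.
\end{equation}

The next theorem is used only for Corollary B.

\begin{theorem}[\cite{ST,ACW,ABC}]\label{t.known}
A generic $f\in\Diff^1_{\Vol}(M)$ satisfies Pesin's entropy formula. If its metric entropy is positive, then it is ergodic and has a dominated splitting $TM=E_1\oplus E_2$, with negative exponents on $E_1$ and positive exponents on $E_2$ almost everywhere. In that case almost every point has stable and unstable manifolds, tangent to $E_1$ and $E_2$ respectively.
\end{theorem}

\subsection{Towers}

Theorem C requires one tower that works for all invariant measures. The following is a smooth form of the small boundary property of Kulesza \cite{Ku} and Lindenstrauss \cite{Li}.

\begin{lemma}\label{l.boundary}
Let $f$ be a diffeomorphism with countably many periodic points. Every point has arbitrarily small open neighborhoods whose boundaries are null for all $f$-invariant probabilities.
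\end{lemma}

\begin{proof}
Fix integers $n_0<\dots<n_d$. The open set where the points $f^{n_i}(x)$ are distinct is a countable union of compact sets $X$ for which the $f^{n_i}(X)$ are pairwise disjoint. Fix such an $X$. The functions $\phi\in C^1(M)$ for which $\Phi=(\phi\circ f^{n_i})_{i=0}^d$ has no zero on $X$ form an open set. This set is also dense: $\Phi(M)$ has empty interior in $\mathbb R^{d+1}$, and a small change of $\phi$ can add any small constant vector to $\Phi|_X$.

So for generic $\phi$, the set $\{\phi=0\}$ contains no periodic point and meets every orbit at most $d$ times. By Poincar\'e recurrence it is null for all invariant probabilities. Take the neighborhood $\{\phi>0\}$, with $\phi$ generic, positive at the given point and negative outside a small ball.
\end{proof}

\begin{lemma}\label{l.tower}
Let $f$ be as above, $n\ge1$ and $\delta>0$. Let $W$ be an open set containing all periodic points of period at most $2n$. There are open sets $Y_1,\dots,Y_q$ of diameter less than $\delta$, compact sets $K_i\subset Y_i$, and a $C^0$-neighborhood $\mathcal N$ of $f$ such that:
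\begin{enumerate}
\item the sets $f^t(Y_i)$, for $|t|\le n$ and $1\le i\le q$, are pairwise disjoint;
\item if $g\in\mathcal N$ and $\mu$ is a $g$-invariant probability, then $K=\bigcup_iK_i$ satisfies
$\mu(W)+(4n+1)\mu(K)\ge1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $M\setminus W$ by open sets $B_1,\dots,B_q$ from Lemma \ref{l.boundary}, of diameter less than $\delta$, with $f^t(B_i)\cap B_i=\emptyset$ for $0<|t|\le2n$. Define inductively
$$Y_i=B_i\setminus\bigcup_{i'<i}\ \bigcup_{|t|\le2n}f^t(\overline{Y_{i'}}),\qquad Y=\bigcup_iY_i.$$
Then (1) holds, and each $\partial Y_i$ is null for all $f$-invariant probabilities. Hence $W\cup\bigcup_{|t|\le2n}f^t(Y)$ has full measure for all of them.

The mass of an open set is a lower semicontinuous function of the measure, and the set of invariant probabilities is compact. So there is an open set $Y'$, with $\overline{Y'}\subset Y$, such that $U=W\cup\bigcup_{|t|\le2n}f^t(Y')$ has mass greater than $1/2$ for all $f$-invariant probabilities. Limits of $g$-invariant probabilities as $g\to f$ are $f$-invariant. Therefore the same bound holds for all invariant probabilities of maps $g$ that are $C^0$-close to $f$. Let $K\subset Y$ be a compact neighborhood of $\overline{Y'}$, and put $K_i=K\cap Y_i$. For $g$ close to $f$ we have $U\subset W\cup\bigcup_{|t|\le2n}g^t(K)$, which gives (2).
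\end{proof}

\section{Proof of the results for volume}

Fix a conservative diffeomorphism with a dominated splitting, and a nonempty proper set $I\subset\{1,\dots,p\}$. For nearby $g$ put
$$E_g=\bigoplus_{i\in I}E_{i,g},\qquad F_g=\bigoplus_{i\notin I}E_{i,g},\qquad k=\dim E_g.$$
Fix $\tau>0$, small compared with the angles of the splitting. Let $\mathcal U\subset\Diff^1_{\Vol}(M)$ be an open neighborhood on which $\|Dg^{\pm1}\|$ and the domination constants are uniformly bounded, and on which any two continuations of a bundle are $\tau$-close. In this section $C,C_1,C_2,\dots$ depend only on $\mathcal U$.

\begin{definition}
A \emph{$\rho$-disk} at $x$ is a map $\exp_x\circ\gamma$, where $\gamma:B_{2\rho}\to T_xM$ is $C^1$, $B_{2\rho}$ is the closed ball of radius $2\rho$ in a $k$-dimensional subspace of $T_xM$, $\gamma(0)=0$, and $D\gamma$ is $\tau$-close to the inclusion. Its \emph{core} is the image of $B_\rho$.
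\end{definition}

\begin{proposition}\label{p.cons}
Let $\eps>0$. For every $g$ in an open and dense subset of $\mathcal U$ there are $\rho\in(0,\eps)$ and a Borel set $\Theta$ with $\Vol(\Theta)>1-\eps$, such that $\Theta$ meets the core of every $\rho$-disk tangent to $E_g$ in $k$-volume at most $\eps\rho^k$.
\end{proposition}

This statement is unchanged when all maps are replaced by their inverses, and inversion reverses the order of the bundles. So we may assume that there is an index $a$ with
\begin{equation}\label{e.adjacent}
a\in I,\qquad a-1\in\{1,\dots,p\}\setminus I.
\end{equation}
Fix $f\in\mathcal U$. Let $\pi_x:T_xM\to E_f(x)$ be the projection along $F_f(x)$. For an integer $N$ and $g\in\mathcal U$, write
$$J_g(x)=\bigl|\det\bigl(D_xg^{-N}|_{E_g(x)}\bigr)\bigr|.$$
We compare $J_g$ with $J_f$ in two ways.

\subsection{The average over a disk}

\begin{lemma}\label{l.area}
Given $N$ and $\eps$, there are $\rho\in(0,\eps)$ and a $C^0$-neighborhood $\mathcal N$ of $f$ with the following property. For $g\in\mathcal U\cap\mathcal N$, the core $\Delta$ of every $\rho$-disk tangent to $E_g$ satisfies
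$$\int_\Delta\frac{J_g}{J_f}\,d\Leb_\Delta\le C_1\rho^k.$$
The constant $C_1$ does not depend on $N$.
\end{lemma}

\begin{proof}
Let $\exp_x\circ\gamma$ be the disk and let $x'=f^{-N}(x)$. Define two maps from $B_{2\rho}$ to $E_f(x')$:
\begin{align*}
\Psi&=\pi_{x'}\circ\exp_{x'}^{-1}\circ\, g^{-N}\circ\exp_x\circ\,\gamma,\\
G&=\pi_{x'}\circ D_xf^{-N}\circ\gamma=D_xf^{-N}\circ\pi_x\circ\gamma.
\end{align*}
The derivative of $\pi_x\circ\gamma$ is close to a fixed isometry. Hence $\|G(u)-G(u')\|\ge c\|u-u'\|$ for some $c=c(N)>0$, and $G(B_{2\rho})$ has $k$-volume at most $CJ_f(x)\rho^k$. Choosing first $\rho$ and then $\mathcal N$ small, uniformly in $x$ and $\gamma$, we obtain
$$\|\Psi-G\|_{C^0}<c\rho/4,\qquad J_f\ge J_f(x)/2\ \text{ on the disk}.$$

The image of the disk under $g^{-N}$ is tangent to $E_g$ and lies in a small ball around $x'$. So $|\det D\Psi|\ge C^{-1}J_g\circ\exp_x\circ\gamma$. In particular, $\det D\Psi$ has constant sign.

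Let $u\in B_\rho$. The point $G(u)$ is at distance at least $c\rho$ from $G(\partial B_{2\rho})$. Therefore $\Psi$ and $G$ have the same degree over $\Psi(u)$, and this degree is $\pm1$. It follows that $\Psi(u)$ has exactly one preimage under $\Psi$, and that $\Psi(u)\in G(B_{2\rho})$. By change of variables,
$$\int_\Delta J_g\,d\Leb_\Delta\le C\int_{B_\rho}|\det D\Psi|\le C\Leb\bigl(G(B_{2\rho})\bigr)\le CJ_f(x)\rho^k.\qedhere$$
\end{proof}

\subsection{The value at a typical point}

\begin{lemma}\label{l.drift}
Let $\mathcal V\subset\mathcal U$ be a $C^1$-neighborhood of $f$, and let $A,\eps>0$. There is $N$ such that every $C^0$-neighborhood of $f$ contains some $g\in\mathcal V$ with
$$\Vol\{J_g>AJ_f\}>1-\eps.$$
\end{lemma}

\begin{proof}
We choose, in this order, a small $\eta\in(0,1/10)$ depending on $\mathcal V$, a large $T$ depending on $\eta$, and a large $n$. We put $N=nT$. Then we choose small boxes, and finally a small scale $r$. The symbol $o(1)$ denotes a quantity which is uniformly as small as we wish once the boxes, and then $r$, are small enough.

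\medskip\noindent{\bf Step 1: the perturbation.}
The periodic points of $f$ have zero volume. Indeed, at a density point of the fixed set of $f^t$ we would have $Df^t=\mathrm{Id}$, which contradicts domination.

By Rokhlin's lemma there is a compact set of nonperiodic points, of volume greater than $(1-\eps/4)/T$, whose iterates at times $0,\dots,T-1$ are disjoint. Cover it, up to a null set, by small disjoint open sets $Y_1,\dots,Y_q$. We can arrange that $Y=\bigcup_iY_i$ also has disjoint iterates at times $0,\dots,T-1$, and that
\begin{equation}\label{e.wander}
f^t(\overline{Y_i})\cap\overline{Y_i}=\emptyset\qquad\text{for }0<t\le N.
\end{equation}
Choose a smooth $\chi:M\to[0,1]$ with compact support in $Y$, such that $K=\{\chi=1\}$ has volume greater than $(1-\eps/4)/T$.

Each $Y_i$ lies in a chart of a fixed finite atlas in which $\Vol$ is Lebesgue measure. Pick $p_i\in Y_i$ and unit vectors $e\in E_{a,f}(p_i)$ and $e'\in E_{a-1,f}(p_i)$. Pick covectors $\alpha,\alpha'$ of norm at most $C$, with $\alpha(e)=\alpha'(e')=1$, such that $\alpha$ vanishes on all bundles of the splitting at $p_i$ except $E_a$, and $\alpha'$ vanishes on all except $E_{a-1}$. In the chart put
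$$w=e-e',\qquad u=\alpha+\alpha',\qquad r_i=r^i,\qquad\theta(y)=u(y)/r_i.$$
Note that $u(w)=0$ and $u(e)=1$. With $P=-\eta r_i^2\chi\cos\theta$, the vector field
$$X=(\partial_eP)\,w-(\partial_wP)\,e$$
is divergence free and supported in $Y_i$. It satisfies
$$X=\eta r_i\chi\sin\theta\,w+O(r_i^2),\qquad DX=\eta\chi\cos\theta\;w\otimes u+O(r_i).$$
Along its flow, $\theta$ and $\chi$ change by $O(r_i)$ in unit time. Also $(w\otimes u)^2=0$. Let $h$ be the time-one map of $X$ on each $Y_i$, and the identity elsewhere. Then
\begin{equation}\label{e.Dh}
Dh=\mathrm{Id}+z\,w\otimes u+O(r_i)\quad\text{on }Y_i,\qquad z=\eta\chi\cos\theta.
\end{equation}
Put $g=f\circ h$. It preserves volume, it lies in $\mathcal V$ if $\eta$ and $r$ are small, and it tends to $f$ in $C^0$ as $r\to0$. Since $h(Y)=Y$, the visits of a $g$-orbit to $Y$ are at least $T$ steps apart.

\medskip\noindent{\bf Step 2: the Jacobian of one step.}
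We measure volume in a $k$-plane $V\subset T_yM$ transverse to $F_f(y)$ by projecting it with $\pi_y$. With this convention, the Jacobian of $D_yf$ on $V$ is exactly $|\det D_yf|_{E_f}|$, whatever $V$ is. Let $j(y)$ be the Jacobian of $D_yh$ on $V=E_g(y)$. Thus $j=1$ outside $Y$.

Let $y\in Y_i$. By \eqref{e.adjacent} we have $\pi_{p_i}w=e$. Let $v\in V$ be the vector with $\pi_{p_i}v=e$. Then $\alpha(v)=1$, so \eqref{e.Dh} gives
$$j(y)=1+z\,u(v)+o(1)=1+z+z\,\alpha'(v)+o(1).$$

We claim that $|\alpha'(v)|\le C\kappa^T+o(1)$. By \eqref{e.adjacent},
$$V\subset E_{\ge a,g}(y)\oplus E_{\le a-2,g}(y),$$
and the two summands make an angle bounded from below. The $T-1$ steps of the orbit before $y$ are unperturbed. By \S\ref{s.dom}, the first summand is therefore $C\kappa^T$-close to $E_{\ge a,f}(y)$. Similarly, $D_yg^T=Df^T\circ D_yh$, so the image of the second summand under $D_yh$ is $C\kappa^T$-close to $E_{\le a-2,f}(h(y))$. Since $u$ vanishes on $E_{\le a-2,f}(p_i)$, formula \eqref{e.Dh} shows that the second summand itself is $(C\kappa^T+o(1))$-close to that space. Finally, $\alpha'$ vanishes on $E_{\ge a,f}(p_i)$ and on $E_{\le a-2,f}(p_i)$. This proves the claim.

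Choose $T$ so that $C\kappa^T\le\eta/400$. Then $\log j\le\log(1+z)+\eta^2/50$ on $Y$. Using $\log(1+z)\le z-z^2/3$ for $|z|\le1/10$, we get
\begin{equation}\label{e.logj}
\log j\le\psi-\frac{\eta^2}{6}\chi^2+\frac{\eta^2}{50}\mathbf 1_Y,\qquad
\psi=\eta\chi\cos\theta-\frac{\eta^2}{6}\chi^2\cos2\theta.
\end{equation}

\medskip\noindent{\bf Step 3: the sum along an orbit.}
Let $\psi_i=\psi\mathbf 1_{Y_i}$ and $0<t<N$. We claim that
$$\int\psi_i\cdot(\psi_{i'}\circ g^t)\,d\Vol\to0\qquad\text{as }r\to0.$$
If $i=i'$, the integrand vanishes for small $r$, by \eqref{e.wander}. If $i>i'$, the function $\psi_{i'}\circ g^t$ has Lipschitz constant $O(r^{-i'})$, while $\partial_e\theta=r^{-i}$ on $Y_i$. Integration by parts in the direction $e$ bounds the integral by $O(r^{i-i'})$. If $i<i'$, use the invariance of volume and exchange the roles of the two factors.

Since $|\psi|\le2\eta$ and $\Vol(Y)\le1/T$, it follows that for small $r$
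$$\int\Bigl(\sum_{t<N}\psi\circ g^t\Bigr)^2d\Vol\le5n\eta^2.$$
If $n$ is large, Chebyshev's inequality gives $\sum_{t<N}\psi\circ g^t\le n\eta^2/50$ outside a set of volume less than $\eps/2$.

In $N$ steps an orbit visits $Y$ at most $n$ times. The mean number of visits to $K$ exceeds $(1-\eps/4)n$. So, outside a set of volume at most $\eps/2$, there are at least $n/2$ visits to $K$. By \eqref{e.logj}, on a set of volume greater than $1-\eps$ we have
$$S:=\sum_{t<N}\log j\circ g^t\le n\eta^2\Bigl(\frac1{50}-\frac1{12}+\frac1{50}\Bigr)\le-\frac{n\eta^2}{25}.$$

On $E_g$, the projected volume and the Riemannian volume agree up to a factor $C$. Therefore
$$\frac1{J_g(g^Nx)}\le Ce^{S(x)}\prod_{t<N}\bigl|\det D_{h(g^tx)}f|_{E_f}\bigr|\le\frac{2Ce^{S(x)}}{J_f(g^Nx)}.$$
The last inequality holds for small $r$, because $h(g^tx)$ is then uniformly close to $f^{t-N}(g^Nx)$. It remains to take $n$ with $e^{n\eta^2/25}>2CA$ and to use the invariance of volume.
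\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{p.cons}]
Let $f\in\mathcal U$ and let $\mathcal V\subset\mathcal U$ be an open neighborhood of $f$. Put $A=C_1/\eps$. Take $N$ from Lemma \ref{l.drift}, then $\rho$ and an open $\mathcal N$ from Lemma \ref{l.area}. The function $J_g$ depends continuously on $g$ in the uniform norm. So the maps $g\in\mathcal V\cap\mathcal N$ with $\Vol\{J_g>AJ_f\}>1-\eps$ form an open set, which is nonempty by Lemma \ref{l.drift}. For each of them, Lemma \ref{l.area} and Markov's inequality show that $\Theta=\{J_g>AJ_f\}$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem A]
A generic $f\in\mathcal U$ satisfies Proposition \ref{p.cons} for all $\eps=2^{-j}$, with data $\rho_j$ and $\Theta_j$. The set $Z=\liminf\Theta_j$ has full volume.

Let $D$ be tangent to $E_f$, and let $D_0\subset D$ be compact. For small $\rho$, the set $D_0$ is covered by $O(\rho^{-k})$ cores of $\rho$-disks contained in $D$. Hence $\Leb_D(D_0\cap\Theta_j)=O(2^{-j})$, and so $\Leb_D(D\cap Z)=0$.

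For each list of dimensions, countably many neighborhoods $\mathcal U$ cover the maps having a dominated splitting with those dimensions. There are finitely many such lists, and finitely many choices of $I$. Intersecting the corresponding residual sets, and the corresponding sets $Z$, proves the theorem.
\end{proof}

Corollary B follows from Theorem \ref{t.known} and Theorem A, applied to $E_1$ and $E_2$.

\begin{remark}\label{r.symp}
Theorem A also holds for generic symplectomorphisms and for the two bundles of any dominated splitting $TM=F\oplus E$. This includes the strong foliations. By inversion it suffices to treat the dominating bundle $E$, and only Steps 1 and 2 change.

At no point are $E$ and $F$ symplectically orthogonal. Otherwise both would be symplectic subspaces along the closure of that orbit, which is incompatible with domination. So in a Darboux chart there is a bounded covector $u$ whose Hamiltonian vector $w$ satisfies $u(\pi w)=\pm1$. Take for $X$ the Hamiltonian vector field of $P$. Then \eqref{e.Dh} holds. Since $E_g$ is $C\kappa^T$-close to $E_f$ on $Y$, we get $j=1\pm z+O(\eta\kappa^T)+o(1)$. The sign does not affect the rest of the proof.
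\end{remark}

\section{Invariant measures of generic diffeomorphisms}

\subsection{Thin sets}

Tangent spaces at nearby points are identified by parallel transport.

\begin{definition}
Let $\Theta\subset M$ be compact, and let $\omega$ be a continuous field of unit covectors on $\Theta$. The pair $(\Theta,\omega)$ is \emph{$(\eps,s)$-thin} if the following holds for every $x\in\Theta$. Whenever a $C^1$ arc $\gamma\subset B(x,s)$ has length at least $\eps s$ and satisfies $|\omega_x(\gamma')|\ge\eps\|\gamma'\|$ throughout, at most a fraction $\eps$ of its length lies in $\Theta$.
\end{definition}

\begin{lemma}\label{l.BC}
Let $(\Theta_j,\omega_j)$ be $(2^{-j},s_j)$-thin, with $s_j\to0$. Let $D$ be a submanifold and $c>0$. Then $\Leb_D$-almost every point of $D$ belongs to only finitely many of the sets
$$D_j=\{x\in D\cap\Theta_j:\ \|\omega_j|_{T_xD}\|\ge c\}.$$
\end{lemma}

\begin{proof}
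Parametrize a piece of $D$ by a $C^1$ embedding $\gamma$ of a closed cube. Divide the cube into equal subcubes, of side comparable to $s_j$, whose images have diameter less than $s_j$.

Suppose that the image of a subcube contains a point $x\in D_j$. For some coordinate $i$, the number $|\omega_{j,x}(\partial_i\gamma)|$ at that point is bounded below by a positive constant independent of $j$. For large $j$, uniform continuity of $D\gamma$ gives half of this bound on the whole subcube. So thinness applies to the image of each segment of the subcube in direction $i$. By Fubini's theorem, $\gamma^{-1}(\Theta_j)$ fills a fraction $O(2^{-j})$ of the subcube.

Hence $\gamma^{-1}(D_j)$ has measure $O(2^{-j})$, and the Borel--Cantelli lemma applies.
\end{proof}

\subsection{The perturbation}

Put $L(g)=4\max(\|Dg\|,\|Dg^{-1}\|)$.

\begin{proposition}\label{p.diss}
Fix integers $k,l\ge0$ with $k+l<d$, an integer $Q\ge2$, and $\eps\in(0,1)$. Every $g$ in an open and dense subset of $\Diff^1(M)$ admits
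\begin{itemize}
\item an integer $m>1/\eps$,
\item a finite union $W$ of balls whose radii have sum less than $\eps$,
\item an $(\eps,s)$-thin pair $(\Theta,\omega)$ with $s<\eps$,
\end{itemize}
such that, with $n=Qm$:
\begin{enumerate}
\item $\mu(W\cup\Theta)\ge1/(20Q)$ for every $g$-invariant probability $\mu$;
\item for all $x\in\Theta$ and $v\in T_xM$,
$$|\omega_x(v)|\le L(g)^{16m}\min\bigl\{R_k(D_xg^n,v),\ R_l(D_xg^{-n},v)\bigr\}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Kupka--Smale diffeomorphisms are dense, and they have finitely many periodic points of each period. Let $f$ be one of them and let $\eta>0$ be small. We construct a map $g$ at $C^1$-distance $O(\eta)$ from $f$ such that the conclusion holds on a neighborhood of $g$.

\medskip\noindent{\bf Step 1: the construction.}
Let $\varphi^t$ be the flow of $\dot y=\sin(2\pi y)/2\pi$ on $\mathbb R$. It satisfies $e^{-|t|}\le(\varphi^t)'\le e^{|t|}$. Put
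$$\eps_1=\eps^2/100,\qquad \Lambda_c=\{y\in\mathbb R:\ \operatorname{dist}(y,\tfrac12\mathbb Z)\le c\}.$$
The integers are repelling and the points of $\frac12+\mathbb Z$ are attracting. So we can choose $m>1/\eps$ such that
\begin{equation}\label{e.alt}
y\in\Lambda_{\eps_1}\quad\text{or}\quad\varphi^{\eta m}(y)\in\Lambda_{\eps_1}\qquad\text{for every }y\in\mathbb R.
\end{equation}
Let $n=Qm$. Let $W$ be a union of open balls, with radii of sum less than $\eps$, centered at the periodic points of period at most $2n$. Apply Lemma \ref{l.tower} with $\delta$ very small, depending on $f$, $n$ and $\eta$. We obtain $Y_i$, $K_i$ and $\mathcal N$, and we discard empty sets $Y_i$.

Fix $i$ and a point $p\in Y_i$. Use the exponential chart at $p$ to regard $Y_i$ as a subset of $T_pM$. Since $k+l<d$, there is a unit covector $\ell$ which vanishes on both $S_k(D_pf^n)$ and $S_l(D_pf^{-n})$. By \eqref{e.sing},
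\begin{equation}\label{e.ell}
|\ell(u)|\le\min\bigl\{R_k(D_pf^n,u),\ R_l(D_pf^{-n},u)\bigr\}.
\end{equation}
For $0\le t<m$, put $\ell_t=\ell\circ(D_pf^t)^{-1}$. Choose $w_t\in T_pM$ with $\ell(w_t)=1$ and $\|D_pf^tw_t\|\,\|\ell_t\|=1$.

Let $K_i'\subset Y_i$ be a compact neighborhood of $K_i$. Let $\chi:Y_i\to[0,1]$ be smooth, compactly supported, and equal to $1$ near $K_i'$. For a small $r>0$ define
$$\phi(y)=r\varphi^\eta(y/r),\qquad b_t(y)=y+\chi(y)\bigl(\phi(\ell y)-\ell y\bigr)w_t.$$
Set $h=f^t\circ b_t\circ f^{-t}$ on $f^t(Y_i)$, for $0\le t<m$ and all $i$. Set $h=\mathrm{Id}$ elsewhere, and let $g=f\circ h$.

On $f^t(Y_i)$ we have
$$Dh=\mathrm{Id}+\chi\cdot(\phi'-1)\,(D_pf^tw_t)\otimes\ell_t+o(1),$$
where $o(1)$ is as small as we wish once $\delta$, and then $r$, are small. So $\|Dh-\mathrm{Id}\|\le2\eta$. Moreover $h\to\mathrm{Id}$ in $C^0$ as $r\to0$. Thus $g$ is a diffeomorphism at $C^1$-distance $O(\eta)$ from $f$, and it lies in the interior of $\mathcal N$.

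Put $H=b_{m-1}\circ\dots\circ b_0$. The levels of the tower are disjoint, so on $Y_i$
\begin{equation}\label{e.orbit}
g^t=f^t\quad(-n\le t\le0),\qquad g^t=f^t\circ H\quad(m\le t\le n).
\end{equation}
For small $r$, on a fixed neighborhood of $K_i'$ we also have
\begin{equation}\label{e.H}
\ell(Hy)=r\varphi^{\eta m}(\ell y/r).
\end{equation}
Let $\mathcal T=\{-m,\dots,-1\}\cup\{m,\dots,2m-1\}$, and define
$$\Theta=\bigcup_i\bigcup_{t\in\mathcal T}f^t\bigl(\{y\in K_i':\ \ell y/r\in\Lambda_{2\eps_1}\}\bigr),$$
where $\ell$ depends on $i$. On $f^t(K_i')$, let $\omega$ be the normalized differential of $\ell\circ f^{-t}$.

\medskip\noindent{\bf Step 2: thinness.}
Choose $s<\eps$, independently of $r$, with the following property. For every $x\in f^t(K_i')$ with $t\in\mathcal T$, the ball $B(x,s)$ lies in $f^t(Y_i)$, and on this ball the differential of $\xi=\ell\circ f^{-t}$ differs from $d_x\xi$ by at most $\eps\lambda/2$, where $\lambda=\|d_x\xi\|$.

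Let $\gamma$ be an arc as in the definition of thinness. Along $\gamma$, the function $\xi$ is monotone with speed between $\eps\lambda/2$ and $2\lambda$. The set $r\Lambda_{2\eps_1}$ has period $r/2$ and density $8\eps_1$. Since $|\gamma|\ge\eps s$, for small $r$ this set meets $\xi(\gamma)$ in measure at most $24\eps_1\lambda|\gamma|$. So $\gamma\cap\Theta$ has length at most $48\eps_1|\gamma|/\eps\le\eps|\gamma|$.

\medskip\noindent{\bf Step 3: property (1).}
Let $y\in K_i$. For small $r$, the point $Hy$ lies in the interior of $K_i'$. By \eqref{e.alt}, \eqref{e.orbit} and \eqref{e.H}, the point $g^t(y)$ lies in the interior of $\Theta$ either for all $-m\le t<0$ or for all $m\le t<2m$.

By compactness, the same holds for every $\tilde g$ close enough to $g$. For such $\tilde g$, the sets $\tilde g^t(K_i)\subset f^t(Y_i)$ with $t\in\mathcal T$ are pairwise disjoint. Hence every $\tilde g$-invariant probability satisfies
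$$\mu(\Theta)\ge\sum_{t\in\mathcal T}\mu(K\cap\tilde g^{-t}\Theta)\ge m\,\mu(K).$$
By Lemma \ref{l.tower}, either $\mu(W)\ge1/4$ or $\mu(K)\ge1/(20n)$. This proves (1).

\medskip\noindent{\bf Step 4: property (2).}
Let $L_0=L(f)/2\ge2$. For small $\eta$ we have $\|Dg^{\pm1}\|\le L_0$, and $L_0\le L(\tilde g)$ for $\tilde g$ near $g$.

Let $x\in\Theta$ and $v\in T_xM$. Write $x=g^t(y)$ and $v=D_yg^tu$, with $t\in\mathcal T$ and $y$ near some $K_i'$. Put $B=D_yH$. By \eqref{e.orbit} and \eqref{e.H},
$$\|B\|\le L_0^{2m},\qquad\ell\circ B=\beta\ell,\qquad L_0^{-m}\le\beta\le L_0^m.$$
The value of $d(\ell\circ f^{-t})$ on $v$ is $\ell(u)$ if $t<0$, and $\beta\ell(u)$ if $t\ge m$. The norm of this covector is at least $L_0^{-2m}$. Therefore
\begin{equation}\label{e.one}
|\omega_x(v)|\le L_0^{3m}|\ell(u)|.
\end{equation}

Since $\delta$ is small, replacing $p$ in \eqref{e.ell} by any other point of $Y_i$ costs at most a factor $4$. Using $D_yg^n=D_{Hy}f^n\circ B$ and $D_yg^{-n}=D_yf^{-n}$, we obtain
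\begin{equation}\label{e.two}
\begin{aligned}
|\ell(u)|&\le L_0^m|\ell(Bu)|\le4L_0^mR_k(D_{Hy}f^n,Bu)\le4L_0^{3m}R_k(D_yg^n,u),\\
|\ell(u)|&\le4R_l(D_yg^{-n},u).
\end{aligned}
\end{equation}
Finally, $D_xg^{\pm n}=Dg^t\circ D_yg^{\pm n}\circ(D_yg^t)^{-1}$ and $|t|\le2m$. So for every index $\nu$,
\begin{equation}\label{e.three}
R_\nu(D_yg^{\pm n},u)\le L_0^{6m}R_\nu(D_xg^{\pm n},v).
\end{equation}
Together, \eqref{e.one}, \eqref{e.two} and \eqref{e.three} give (2) for $g$, with the constant $4L_0^{12m}$. Passing to a sufficiently close $\tilde g$ costs another factor $4$, and $16L_0^{12m}\le L(\tilde g)^{16m}$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem C]
A generic $f$ satisfies Proposition \ref{p.diss} for all $k,l,Q$ and all $\eps=2^{-j}$. Fix $k$ and $l$. For each $Q$, denote the data by $m_j,W_j,\Theta_j,\omega_j$, and define
\begin{align*}
\Theta_j^*&=\bigl\{x\in\Theta_j\cap\Reg_{k,l}:\ \|\omega_j|_{E^-(x)}\|\le1/j,\ \ \|\omega_j|_{E^+(x)}\|\le1/j\bigr\},\\
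Z_{k,l,Q}&=\Reg_{k,l}\cap\limsup_{j\to\infty}\,(W_j\cup\Theta_j^*),\\
Z_{k,l}&=\bigcup_{Q\ge2}\ \bigcup_{t\in\mathbb Z}f^t(Z_{k,l,Q}).
\end{align*}

We first show that $Z_{k,l}$ has full measure in $\Reg_{k,l}$. Let $\mu$ be ergodic with $\mu(\Reg_{k,l})=1$. Take $\zeta>0$ as in \eqref{e.gap}, and choose $Q$ with $L(f)^{16}e^{-\zeta Q}\le e^{-1}$. Suppose that $x\in\Theta_j\cap\Reg_{k,l}$ satisfies \eqref{e.gap} for $n=Qm_j$. By property (2) of Proposition \ref{p.diss}, $\omega_j$ has norm at most $e^{-m_j}\le1/j$ on both $E^-(x)$ and $E^+(x)$. Since $m_j\to\infty$, it follows that $\mu(\Theta_j\setminus\Theta_j^*)\to0$. Property (1) now gives $\mu(Z_{k,l,Q})\ge1/(20Q)$, and ergodicity gives $\mu(Z_{k,l})=1$. By ergodic decomposition, $\Reg_{k,l}\setminus Z_{k,l}$ is null for all invariant probabilities.

Next let $D$ be a submanifold. We show that the set of $x\in D\cap Z_{k,l}$ at which $T_xD$ covers $E^0(x)$ is $\Leb_D$-null. The Oseledets splitting is invariant, so after replacing $D$ by its iterates it suffices to treat each $Z_{k,l,Q}$.

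A compact piece of $D$ meets a ball of small radius $\rho$ in volume $O(\rho)$. So it meets $W_j$ in volume $O(2^{-j})$, and almost every point of $D$ lies in only finitely many $W_j$.

Suppose that $T_xD$ covers $E^0(x)$, that is, $T_xD+E^-(x)+E^+(x)=T_xM$. By compactness there is a rational $c>0$ such that every unit covector of norm at most $c$ on $E^-(x)$ and on $E^+(x)$ has norm at least $c$ on $T_xD$. If $x$ lies in infinitely many $\Theta_j^*$, it therefore lies in infinitely many of the sets $D_j$ of Lemma \ref{l.BC} for this $c$. By that lemma, such points form a null set.

Every Oseledets space is $E^0$ for exactly one pair $(k,l)$. So the theorem holds with
$$Z=\Reg(f)\setminus\bigcup_{k+l<d}\bigl(\Reg_{k,l}\setminus Z_{k,l}\bigr).\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary D]
In (1), almost every conditional measure is carried by the points of $Z$ at which the tangent space of its submanifold contains an Oseledets space. By Theorem C, this set is null in the submanifold. The tangent spaces of unstable and of strong unstable manifolds are sums of Oseledets spaces almost everywhere. This excludes SRB and $u$-Gibbs measures.

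For (2), take the set of points of $Z$ with simple spectrum. At such a point every line covers some Oseledets space, so this set is null in every $C^1$ curve.
\end{proof}

Our argument does not treat a submanifold whose tangent space projects to a proper subspace of every Oseledets space. For curves, this can happen only when some exponent is multiple.

\begin{problem}
Is every invariant probability of a generic $f\in\Diff^1(M)$ carried by a set which meets every $C^1$ curve in zero length?
\end{problem}

\end{document}
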